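\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\fl}{\mathbf{F}}
\newcommand{\rect}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Aop}{\mathcal{A}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\set}[1]{\left\{{#1}\right\}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
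\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The unique predual problem for flat cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lipschitz functions are the flat cochains of degree zero, and the spaces they form have strongly unique preduals by theorems of Weaver and of Aliaga, C\'uth and Vico. We solve the corresponding problem in every positive degree. The space of flat $k$-chains in a Banach space or in a complete Riemannian manifold is the strongly unique predual of the space of flat cochains. The same holds for the chains generated by the rectifiable currents of an arbitrary complete metric space $M$, when the flat norm is computed in $\ell_\infty(M)$. In Euclidean space we prove more: Whitney's flat chains have property (X) of Godefroy and Talagrand, and so do the preduals of the Sobolev spaces $W^{m,\infty}$ and of the space of bounded solutions of any homogeneous system of constant rank.
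\end{abstract}

\maketitle

\section*{Introduction}

Every isometric predual of a Banach space $X$ can be realized as a closed subspace $Y\subset X^*$ such that evaluation maps $X$ isometrically onto $Y^*$, and we reserve the word \emph{predual} for such subspaces. When there is exactly one, it is called the \emph{strongly unique predual} of $X$. This means that the norm of $X$ determines its weak$^*$ topology, so that all linear isometries of $X$ onto dual spaces are adjoint operators. The property fails for $\ell_1$, but it holds for $L_\infty$ \cite{Grothendieck}, for von Neumann algebras \cite{Sakai} and for $H^\infty$ \cite{Ando}; we refer to \cite{Godefroy} for a survey. Spaces of Lipschitz functions joined this list more recently. Weaver \cite{Weaver} treated the space $\Lip(M)$ of bounded Lipschitz functions on a metric space $M$. The space $\Lip_0(M)$, whose predual is the Lipschitz-free space $\FF(M)$, was treated by Aliaga and Vico \cite{AV} for finite-dimensional convex $M$, and then by Aliaga, C\'uth and Vico \cite{ACV} for all $M$.

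Lipschitz functions are the first term of a cochain complex. In Whitney's geometric integration theory \cite{Whitney}, $\Lip(\RR^n)$ is the dual of the space of flat $0$-chains. The dual of the space of flat $k$-chains is the space of \emph{flat $k$-cochains}, which Wolfe's theorem identifies with the bounded $k$-forms that have bounded exterior derivative. The theory has since been carried over to Banach and metric spaces \cite{Adams,AK,DPH,Snipes}. The unique predual problem therefore makes sense in every degree, where it asks whether the chains can be recovered from the norm of the cochains. In $\RR^n$ the extreme cases $k=0$ and $k=n$ are the theorems of Weaver and Grothendieck. We have not seen the intermediate degrees discussed in print, and to our knowledge the answer was unknown even for flat $1$-forms in the plane. The purpose of this note is to give a positive answer for all $k$.

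Let $N$ be a complete metric space, and let $\rect_k(N)$ be the space of real rectifiable $k$-currents in $N$ in the sense of Ambrosio and Kirchheim \cite{AK}, with mass $\mass$. Given $\lambda\geq 0$, consider the seminorm
$$
\fl_\lambda(T)=\inf\set{\mass(R)+\lambda\mass(S) \,:\, T=R+\partial S,\ R\in\rect_k(N),\ S\in\rect_{k+1}(N)}
$$
on $\rect_k(N)$. We write $\FF_k^\lambda(N)$ for the associated Banach space and, if $M\subset N$ is closed, $\FF_k^\lambda(M,N)$ for the closure of $\rect_k(M)$ in it. The choice $\lambda=1$ gives the flat norm, and $\FF_k^1(\RR^n)$ is Whitney's space. The choice $\lambda=0$ gives a homogeneous version, whose dual consists of closed cochains and plays the role of $\Lip_0$.

\begin{theorem}
\label{th:1}
Let $N$ be a closed convex subset of a Banach space or a complete Riemannian manifold, and let $M$ be any closed subset of $N$. Then $\FF_k^\lambda(M,N)$ is the strongly unique predual of its dual for all $k\geq 1$ and $\lambda\geq 0$.
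\end{theorem}

The case $M=N$ covers the full space of flat chains. At the other end, $M$ may be any complete metric space, embedded in $N=\ell_\infty(M)$ as in Gromov's definition of filling volume \cite{Gromov}.

The arguments in degree zero depend on the order between functions \cite{Weaver}, on finite dimension \cite{AV}, or on paths and molecules \cite{ACV}, and none of these is available here. We do use a device common to those three papers, which is to detect vanishing on an open set by means of translates of the unit ball. We combine it with a decomposition of cochains around a rectifiable set into weakly unconditionally Cauchy (wuC) series. The sums of such series do not depend on the predual, by an observation of Godefroy and Talagrand \cite{GT}.

In Euclidean space, wuC series alone determine the predual. Following \cite{GT}, a Banach space $Y$ has \emph{property (X)} if it contains every $z\in Y^{**}$ that satisfies
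\begin{equation}
\label{eq:X}
z\Big(w^*\text{-}\sum_j x_j\Big)=\sum_j z(x_j)\qquad\text{for every wuC series $\textstyle\sum_j x_j$ in $Y^*$.}
\end{equation}

\begin{theorem}
\label{th:2}
The following spaces have property (X):
\begin{enumerate}[label={\upshape{(\alph*)}}]
\item the canonical predual of the space of bounded solutions of $\Aop u=0$ on $\RR^n$, where $\Aop$ is any homogeneous differential operator with constant coefficients and constant rank,
\item Whitney's space of flat $k$-chains in $\RR^n$, for $1\leq k\leq n$, and
\item the canonical predual of $W^{m,\infty}(\RR^n)$, for $m\geq 1$.
\end{enumerate}
Hence each of their closed subspaces is weakly sequentially complete, and is the strongly unique predual of its dual under every equivalent norm.
\end{theorem}

The closest earlier result is Bourgain's theorem \cite{Bourgain} that duals of spaces of smooth functions are weakly sequentially complete. The technique of cutting off inside a space that is a module up to compact errors comes from that circle of ideas (see also \cite{Saccone}). For $\Aop=\operatorname{curl}$ the space in (a) is $\FF(\RR^n)$, for which the question of property (X) was raised by Godefroy and Lerner \cite{GL} (see also \cite{KP}). Our concern here is with forms of higher degree and derivatives of higher order.

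Each theorem is proved in its own section. All Banach spaces are real and $B_X$ stands for the closed unit ball of $X$. Recall that $\sum_j x_j$ is wuC precisely when the finite sums $\sum_j\pm x_j$ are uniformly bounded, and that such a series converges in any weak$^*$ topology.

\section{Proof of Theorem 1}
\label{sec:1}

We begin by listing what we need from \cite{AK}. A $k$-current $T$ in $N$ is a multilinear functional $T(f,\pi)$ of a bounded Borel function $f$ and a $k$-tuple $\pi=(\pi_1,\ldots,\pi_k)$ of Lipschitz functions. It has a finite mass measure $\norm{T}$, of total mass $\mass(T)$. Restriction to a Borel set, push-forward by a Lipschitz map, and boundary are given by
$$
(T\res A)(f,\pi)=T(f\chi_A,\pi),\qquad \rho_\#T(f,\pi)=T(f\circ\rho,\pi\circ\rho),\qquad \partial S(f,\pi)=S(1,f,\pi),
$$
where $f$ is also Lipschitz in the last formula. The current $T$ is \emph{rectifiable} if $\norm{T}$ is concentrated on a countably $k$-rectifiable set and vanishes on $\mathcal{H}^k$-null sets. Currents in a closed subset of $N$ are identified with currents in $N$ concentrated on that subset. The following facts hold for $T\in\rect_k(N)$; see \cite[Sections 2--4]{AK}, in particular Proposition 2.7 and Theorems 3.5, 3.8 and 4.5.
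\begin{enumerate}[label={\upshape{(C\arabic*)}}]
\item For each Borel set $A$, $\mass(T\res A)=\norm{T}(A)$ is the supremum of $\sum_i|T(\chi_{A_i},\pi^i)|$ over all countable Borel partitions $(A_i)$ of $A$ and all $k$-tuples $\pi^i$ of $1$-Lipschitz functions.
\item $T(f\chi_A,\pi)=0$ if some $\pi_i$ is constant on $A$. In particular, $\rho_\#(T\res A)$ depends only on the restriction of $\rho$ to $A$.
\item Push-forward preserves rectifiability and commutes with $\partial$, and $\mass(\rho_\#T)\leq\Lip(\rho)^k\mass(T)$.
\item $\rect_k(\RR^k)$ is isometric to $L_1(\RR^k)$, with $\vartheta\in L_1$ corresponding to the current $[\vartheta]$ of integration against $\vartheta$, and $\rect_{k+1}(\RR^k)=\set{0}$.
\item $T$ is the sum, convergent in mass, of currents $\sigma_\#[\vartheta]$ where $K\subset\RR^k$ is compact, $\vartheta\in L_1(K)$ and $\sigma:K\to N$ is a bi-Lipschitz embedding.
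\end{enumerate}
In $\RR^n$ these are the classical real rectifiable currents with their usual mass. A flat chain is an absolutely convergent series of polyhedral chains, with sum of flat norms as close as desired to its own. So its flat norm can be computed with rectifiable $R$ and $S$, which explains why $\FF^1_k(\RR^n)$ is Whitney's space.

Fix $M$, $N$, $k$ and $\lambda$ as in Theorem \ref{th:1}, and put
$$
Y_N=\FF_k^\lambda(N),\qquad X_N=Y_N^*,\qquad Y=\FF_k^\lambda(M,N),\qquad X=Y^* .
$$
Let $q:X_N\to X$ be the restriction map, which is a weak$^*$ continuous surjection of norm at most $1$. By the definition of $\fl_\lambda$, the ball $B_{X_N}$ consists of the linear functionals $\omega$ on $\rect_k(N)$ such that
\begin{equation}
\label{eq:dual ball}
\abs{\omega(T)}\leq\mass(T)\qquad\text{and}\qquad\abs{\omega(\partial S)}\leq\lambda\mass(S)
\end{equation}
for all $T\in\rect_k(N)$ and all $S\in\rect_{k+1}(N)$ with $\partial S\in\rect_k(N)$.

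We will compare $Y$ with another predual $Z$ of $X$ using two tools. The first one is valid in any Banach space, and its short proof is recalled at the end of the section.

\begin{lemma}[cf.~\cite{GT}]
\label{lm:wuc}
If $Y$ and $Z$ are preduals of a Banach space $X$, then every wuC series in $X$ has the same sum for $\sigma(X,Y)$ and for $\sigma(X,Z)$.
\end{lemma}

The second one says that $\sigma(X,Z)$-limits respect open sets. It is the counterpart for cochains of the statements about functions that are constant on a ball in \cite{Weaver,AV,ACV}, with calibrations taking the place of distance functions. For an open set $U\subset N$, let
$$
\II(U)=\set{\omega\in X_N \,:\, \omega(T\res U)=0\text{ for all }T\in\rect_k(N)} .
$$

\begin{proposition}
\label{pr:local}
Let $Z$ be a predual of $X$ and let $U\subset N$ be open. Suppose that $(\omega_\alpha)$ is a bounded net in $\II(U)$ and that $q\omega_\alpha\to g$ in $\sigma(X,Z)$. Then $g(T\res U)=0$ for all $T\in\rect_k(M)$.
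\end{proposition}

\begin{proof}
We may assume that $\norm{\omega_\alpha}\leq 1$. Let $\pi$ be a $k$-tuple of $1$-Lipschitz functions on $N$ such that $\pi_1$ vanishes outside of $U$, and define $h(T)=T(1,\pi)$. By (C1) and (C2), we have $\abs{h(T)}\leq\norm{T}(U)$ and $h(\partial S)=S(1,1,\pi)=0$. On the other hand,
$$
\abs{\omega_\alpha(T)}=\abs{\omega_\alpha(T\res(N\setminus U))}\leq\norm{T}(N\setminus U).
$$
So $\omega_\alpha\pm h$ satisfy \eqref{eq:dual ball}, and the net $(q\omega_\alpha)$ lies in $(B_X+qh)\cap(B_X-qh)$. This set is $\sigma(X,Z)$-closed, hence it contains $g$. Therefore
\begin{equation}
\label{eq:calibration}
\abs{g(T)}\leq\mass(T)-\abs{T(1,\pi)}\qquad\text{for all }T\in\rect_k(M).
\end{equation}

Now consider an open ball $B(x,r)$ in $N$ with $B(x,2r)\subset U$, and let $\pi$ be an arbitrary $k$-tuple of $1$-Lipschitz functions. Set $\psi=\max\set{0,2r-d(\cdot,x)}$. The function
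$$
\max\set{-\psi,\min\set{\psi,\pi_1-\pi_1(x)}}
$$
is $1$-Lipschitz, vanishes outside of $U$, and equals $\pi_1-\pi_1(x)$ on $B(x,r)$. Using it instead of $\pi_1$ in \eqref{eq:calibration}, and applying (C2), we obtain
$$
\abs{g(T\res A)}\leq\norm{T}(A)-\abs{T(\chi_A,\pi)}
$$
for all $T\in\rect_k(M)$ and all Borel sets $A\subset B(x,r)$. The set function $A\mapsto g(T\res A)$ is a signed measure, as it is dominated by $\norm{T}$. Adding the last inequality over the members of a partition of $A$ and using (C1), we see that this measure vanishes on all Borel subsets of $B(x,r)$. Since $\norm{T}$ is concentrated on a separable set, countably many such balls cover $\norm{T}$-almost all of $U$, and the result follows.
\end{proof}

The hypothesis on $N$ will only be used through the following property.
\begin{enumerate}
\item[(R)] $N$ is isometric to a subset of a convex set $C$ in a Banach space, in such a way that each point of $N$ lies in a relatively open set $V\subset C$ admitting a Lipschitz map $p:V\to N$ that fixes $V\cap N$ pointwise.
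\end{enumerate}
If $N$ is convex we take $C=V=N$. If $N$ is a manifold, we let $C$ be any Banach space containing it. Given a bi-Lipschitz chart $\phi$ around a point, we extend $\phi$ to a Lipschitz map $\Phi$ on $C$ by McShane's theorem, and take $p=\phi^{-1}\circ\Phi$ on a small ball $V$.

\begin{definition}
A \emph{patch} is a subset of $N$ that is a bi-Lipschitz image of a compact subset of $\RR^k$ and is contained in one of the sets $V$ from (R).
\end{definition}

Applying (C5) in $M$ and cutting each $K$ along a fine cubical grid, we see that the rectifiable currents concentrated on patches contained in $M$ span a dense subspace of $Y$.

The main step is the next decomposition. It splits a cochain into a part that factors through $L_\infty$ and a wuC series whose terms vanish near a given patch, and it does so uniformly over the unit ball. The use of dyadic layers is in the spirit of Kalton's decomposition of Lipschitz-free spaces \cite{Kalton}. Multiplying a cochain by a thin cutoff would destroy the bound on its coboundary, so we deform the space instead.

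\begin{proposition}
\label{pr:decomposition}
Let $\Gamma$ be a patch. Then there exist weak$^*$ continuous operators $\Sigma:X_N\to L_\infty(\RR^k)$ and $\Pi:L_\infty(\RR^k)\to X_N$, bounded operators $Q_j:X_N\to X_N$ and open sets $U_j\supset\Gamma$ for $j\geq 0$, and a constant $c$, such that
\begin{enumerate}[label={\upshape{(\alph*)}}]
\item $Q_j(X_N)\subset\II(U_j)$ for all $j$,
\item $\big\|\sum_{j=0}^m Q_j\omega_j\big\|\leq c$ for all $m$ and all $\omega_0,\ldots,\omega_m\in B_{X_N}$, and
\item $\omega=\Pi\Sigma\omega+\sum_{j\geq 0}Q_j\omega$ in $\sigma(X_N,Y_N)$ for all $\omega\in X_N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Gamma=\sigma(K)\subset V$, and let $p:V\to N$ be as in (R). Extend $\sigma^{-1}$ to a Lipschitz map $\pi:N\to\RR^k$ by McShane's theorem. Extend also $\sigma$ to a Lipschitz map $\sigma:\RR^k\to\conv(\Gamma)\subset C$ by Whitney's partition of unity construction, which is valid for Banach space targets \cite{JLS}. Choose a compact neighborhood $D$ of $K$ with $\sigma(D)\subset V$, and put $\tau=p\circ\sigma:D\to N$.

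If $T=R+\partial S$ then $\pi_\#T=\pi_\#R$ by (C3) and (C4), so $\pi_\#$ defines a bounded operator $Y_N\to L_1(\RR^k)$. We let $\Pi$ be its adjoint. We let $\Sigma$ be the adjoint of the bounded operator $L_1(\RR^k)\to Y_N$ given by $\vartheta\mapsto\tau_\#[\vartheta\chi_D]$.

For $x\in N$, set $\delta(x)=\dist(x,\Gamma)$ and $v(x)=\sigma(\pi(x))-x$. The map $v$ is Lipschitz, say with constant $a$, and it vanishes on $\Gamma$, so $\norm{v(x)}\leq a\delta(x)$. As $\Gamma$ is compact, there is $\ep>0$ such that $\pi(x)\in D$ and the segment $[x,x+v(x)]$ lies in $V$ whenever $\delta(x)\leq 2\ep$. Put $\ep_j=2^{-j}\ep$ and
$$
\theta_j(x)=\min\set{1,\max\set{0,2-2\delta(x)/\ep_j}},
$$
and define $\rho_j:N\to N$ by
$$
\rho_j(x)=\begin{cases} p\big(x+\theta_j(x)v(x)\big) &\text{if }\delta(x)\leq 2\ep,\\ x &\text{otherwise.}\end{cases}
$$
Letting $U_j=\set{\delta<\ep_{j+1}}$, we have
\begin{equation}
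\label{eq:rho}
\rho_j=\tau\circ\pi\ \text{ on }U_j\qquad\text{and}\qquad\rho_j=\mathrm{id}\ \text{ on }\Gamma\cup\set{\delta\geq\ep_j}.
\end{equation}

We claim that the maps $\rho_j$ have a common Lipschitz constant $L\geq 1$. If $\theta_j(x)\neq 0$ then $\norm{v(x)}\leq a\ep_j$, so for every $y\in N$
$$
\norm{\theta_j(x)v(x)-\theta_j(y)v(y)}\leq\abs{\theta_j(x)-\theta_j(y)}\norm{v(x)}+\norm{v(x)-v(y)}\leq 3a\norm{x-y}.
$$
Thus $\rho_j$ is $(1+3a)\Lip(p)$-Lipschitz on $\set{\delta\leq 2\ep}$, and it is the identity on $\set{\delta\geq\ep}$. In the remaining case $\delta(x)<\ep$ and $\delta(y)>2\ep$, we have $\rho_j(y)=y$ and $\norm{\rho_j(x)-x}\leq a\ep\Lip(p)\leq a\Lip(p)\norm{x-y}$. This proves the claim.

By (C3), $(\rho_j)_\#$ acts on $Y_N$ with norm at most $L^{k+1}$. Denote its adjoint by $\rho_j^*$ and define
$$
Q_0=\rho_0^*-\Pi\Sigma\qquad\text{and}\qquad Q_j=\rho_j^*-\rho_{j-1}^*\quad\text{for }j\geq 1 .
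$$
If $T$ is concentrated on $U_j$, then $\pi_\#T$ is concentrated on $D$, and \eqref{eq:rho} and (C2) give $(\rho_i)_\#T=\tau_\#\pi_\#T$ for all $i\leq j$. This yields (a).

For (b), let $\Delta_j=(\rho_j)_\#-(\rho_{j-1})_\#$. By \eqref{eq:rho}, the maps $\rho_j$ and $\rho_{j-1}$ agree outside of the layer $A_j=\set{\ep_{j+1}\leq\delta<\ep_{j-1}}$, and no point belongs to more than two layers. So, for a rectifiable current $R$ of dimension $k$ or $k+1$,
$$
\sum_{j\geq 1}\mass(\Delta_jR)=\sum_{j\geq 1}\mass\big(\Delta_j(R\res A_j)\big)\leq 2L^{k+1}\sum_{j\geq 1}\norm{R}(A_j)\leq 4L^{k+1}\mass(R).
$$
Since $\Delta_j$ commutes with $\partial$, we may apply this to both terms of a decomposition $T=R+\partial S$ and get $\sum_{j\geq 1}\fl_\lambda(\Delta_jT)\leq 4L^{k+1}\fl_\lambda(T)$. Hence (b) holds with $c=\norm{Q_0}+4L^{k+1}$.

Finally, $\Pi\Sigma\omega+\sum_{j=0}^mQ_j\omega=\rho_m^*\omega$. This sequence is bounded, and for $T\in\rect_k(N)$ we have
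$$
\mass\big((\rho_m)_\#T-T\big)\leq(1+L^k)\norm{T}(\set{0<\delta<\ep_m})\longrightarrow 0
$$
by \eqref{eq:rho}. This proves (c).
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{th:1}]
Let $Z$ be a predual of $X$. We claim that $q\omega_\alpha\to 0$ in $\sigma(X,Z)$ whenever $(\omega_\alpha)$ is a $\sigma(X_N,Y_N)$-null net in $B_{X_N}$. The theorem follows from this. Indeed, for each $z\in Z$ the functional $z\circ q$ is then weak$^*$ continuous on $B_{X_N}$, so it belongs to $Y_N$ by the Krein--\v{S}mulyan theorem. It vanishes on $\ker q=Y^\perp$, so it belongs to $Y$. Thus $Z$ is a closed subspace of $Y$ that separates the points of $Y^*$, and $Z=Y$.

It is enough to prove the claim for universal nets. In that case $(q\omega_\alpha)$ has a $\sigma(X,Z)$-limit $g$, and we must show that $g(T)=0$ for every $T\in\rect_k(M)$ concentrated on a patch $\Gamma$. Apply Proposition \ref{pr:decomposition} to $\Gamma$, and let $g_j$ be the $\sigma(X,Z)$-limit of the bounded universal net $(qQ_j\omega_\alpha)$. By item (a) and Proposition \ref{pr:local},
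\begin{equation}
\label{eq:gj}
g_j(T)=0\qquad\text{for all }j\geq 0 .
\end{equation}

Fix $z\in Z$. By items (b) and (c) and Lemma \ref{lm:wuc}, we have
\begin{equation}
\label{eq:expansion}
z(q\omega_\alpha)=z(q\Pi\Sigma\omega_\alpha)+\sum_{j\geq 0}z(qQ_j\omega_\alpha)
\end{equation}
for every $\alpha$. Let us pass to the limit on the right-hand side. If $(E_i)$ are disjoint measurable subsets of $\RR^k$ with union $E$, then $\sum_i q\Pi\chi_{E_i}$ is a wuC series with $\sigma(X,Y)$-sum $q\Pi\chi_E$. By Lemma \ref{lm:wuc}, the set function $E\mapsto z(q\Pi\chi_E)$ is countably additive, so $z\circ q\Pi\in L_1(\RR^k)$ by the Radon--Nikod\'ym theorem. As $\Sigma$ is weak$^*$ continuous, $z(q\Pi\Sigma\omega_\alpha)\to 0$. Moreover, item (b) gives $\sum_j\norm{z\circ qQ_j}\leq c\norm{z}$, so the series in \eqref{eq:expansion} converges uniformly in $\alpha$. We conclude that $z(g)=\sum_jz(g_j)$.

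In other words, $g=\sum_jg_j$ in $\sigma(X,Z)$. This series is wuC, because $\|\sum_{j\leq m}\pm g_j\|\leq c$ by (b) and the $\sigma(X,Z)$-closedness of $cB_X$. By Lemma \ref{lm:wuc} once more, it converges to $g$ in $\sigma(X,Y)$ too. Hence $g(T)=\sum_jg_j(T)=0$ by \eqref{eq:gj}.
\end{proof}

\begin{remark}
\label{rm:free}
Let $N$ be a Banach space and suppose that any two points of $M$ are joined by a rectifiable curve in $M$. Then $\partial$ identifies $\FF_1^0(M,N)$ isometrically with $\FF(M)$. The inequality $\norm{\partial T}\leq\fl_0(T)$ is immediate. For the converse, with $T$ compactly supported, one writes $\partial T$ as a nearly optimal series of molecules, lets $R$ be the corresponding series of segments, and fills the cycle $T-R$ with a cone. So Theorem \ref{th:1} contains the theorem of \cite{ACV} for such $M$, and in particular for length spaces, with a different proof.
\end{remark}

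\begin{remark}
The proof applies to every complete metric space $N$ with property (R), such as a Lipschitz manifold or a Lipschitz retract of a convex set. We do not know whether (R) can be dropped, that is, whether fillings may be taken inside an arbitrary complete metric space.
\end{remark}

It remains to recall why Lemma \ref{lm:wuc} holds.

\begin{proof}[Proof of Lemma \ref{lm:wuc}]
Let $s_m$ be the partial sums of the series, and let $s_Y$ and $s_Z$ be their limits in the two topologies. There is a constant $c$ such that
$$
(s_{m_2}-s_{m_1})+(s_{m_4}-s_{m_3})+\cdots+(s_{m_{2r}}-s_{m_{2r-1}})\in cB_X
$$
whenever $m_1<\cdots<m_{2r}$. Let $m_{2r},m_{2r-1},\ldots,m_1$ tend to infinity one after another, using $\sigma(X,Y)$ for the even positions and $\sigma(X,Z)$ for the odd ones. The ball $cB_X$ is closed in both topologies, so $r\norm{s_Y-s_Z}\leq c$. As $r$ is arbitrary, $s_Y=s_Z$.
\end{proof}

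\section{Proof of Theorem 2}
\label{sec:2}

We first describe the spaces in item (a). Let $V$ and $W$ be finite-dimensional Euclidean spaces, and let $\Aop=\sum_{\abs{\alpha}=\ell}A_\alpha\partial^\alpha$, where $\ell\geq 1$ and the maps $A_\alpha:V\to W$ are linear. One says that $\Aop$ has \emph{constant rank} if the rank of $A(\xi)=\sum A_\alpha\xi^\alpha$ is the same for all $\xi\in\RR^n\setminus\set{0}$. We assume this, and in this section we write
$$
X=\set{u\in L_\infty(\RR^n;V) \,:\, \Aop u=0\text{ in the sense of distributions}} .
$$
This space is weak$^*$ closed, and its canonical predual is $Y=L_1(\RR^n;V)/X_\perp$. Since $Y$ is separable, bounded subsets of $X$ are weak$^*$ metrizable. Let $\Sph=\RR^n\cup\set{\infty}$ be the one-point compactification, and put $X_c=X\cap C(\Sph;V)$.

Let $Q(\xi)$ be the orthogonal projection onto $(\ker A(\xi))^\perp$. Then $Q(\xi)=A^\dagger(\xi)A(\xi)$, where the Moore--Penrose inverse $A^\dagger$ is homogeneous of degree $-\ell$ and, by the rank assumption, smooth away from the origin. The symbol $Q$ is real and even, so it defines a Fourier multiplier $Q(D)$ on $L_2(\RR^n;V)$. Using it to correct the error caused by a cutoff is standard in compensated compactness \cite{FM}. We need to know that the correction is compact in the uniform norm.

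\begin{lemma}
\label{lm:cutoff}
Let $\varphi\in C_c^\infty(\RR^n)$. Then $S_\varphi u=Q(D)(\varphi u)$ defines a bounded operator $S_\varphi:X\to C_0(\RR^n;V)$ that maps weak$^*$ null sequences to norm null sequences, and $\varphi u-S_\varphi u\in X$ for all $u\in X$.
\end{lemma}

\begin{proof}
The field $\varphi u-S_\varphi u$ is annihilated by $\Aop$ because $A(\xi)(I-Q(\xi))=0$. Since $\Aop u=0$, the Leibniz rule gives $\Aop(\varphi u)=\sum_{\abs{\beta}<\ell}\partial^\beta(\psi_\beta u)$ for certain smooth, compactly supported matrix functions $\psi_\beta$ that do not depend on $u$. Take $\chi\in C_c^\infty(\RR^n)$ equal to $1$ near the origin. Then
$$
\widehat{S_\varphi u}=\chi Q\,\widehat{\varphi u}+\sum_{\abs{\beta}<\ell}i^{\abs{\beta}-\ell}(1-\chi)\xi^\beta A^\dagger\,\widehat{\psi_\beta u}.
$$
The multiplier $\chi Q$ is integrable, so its kernel belongs to $C_0$. The other multipliers are smooth, and homogeneous of degree at most $-1$ for large $\xi$. Their dyadic pieces at frequency $2^j$ thus have kernels with $L_1$ norm $O(2^{-j})$, so their kernels are integrable.

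Hence $S_\varphi$ is a finite sum of operators $u\mapsto\kappa*(\psi u)$, with $\psi\in C_c^\infty$ and with $\kappa$ in $C_0$ or in $L_1$. Each of them is a limit in operator norm of operators of the same form with $\kappa$ continuous and compactly supported. For those, the image of a weak$^*$ null sequence is equicontinuous, supported in a fixed compact set and pointwise null, so it is uniformly null.
\end{proof}

The constants and $C_c^\infty(\RR^n)$ span a dense subspace of $C(\Sph)$, so Lemma \ref{lm:cutoff} implies that
\begin{equation}
\label{eq:rich}
\dist(\varphi u_j,X)\longrightarrow 0\qquad\text{for all $\varphi\in C(\Sph)$ and all weak$^*$ null sequences $(u_j)$ in $X$.}
\end{equation}
It also provides a good supply of continuous solutions.

\begin{lemma}
\label{lm:density}
There is $c\geq 1$ such that $B_X$ is contained in the weak$^*$ closure of $cB_{X_c}$.
\end{lemma}

\begin{proof}
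By mollification, it suffices to approximate continuous fields $u\in B_X$. Fix $\varphi\in C_c^\infty(\RR^n)$ with $0\leq\varphi\leq 1$ and $\varphi(0)=1$. For $r>0$, the field $u(r\,\cdot)$ belongs to $B_X$. Let $w_r$ be its image under $S_\varphi$, and put
$$
v_r(x)=\varphi(x/r)u(x)-w_r(x/r)+w_r(0).
$$
Since $X$ is dilation invariant and contains the constants, $v_r\in X_c$, and $\norm{v_r}\leq 1+2\norm{S_\varphi}$. The set $S_\varphi(B_X)$ is norm compact by Lemma \ref{lm:cutoff}, so the fields $w_r$ are equicontinuous at $0$. Therefore $v_r\to u$ pointwise and boundedly as $r\to\infty$.
\end{proof}

The heart of the proof is a stopping time argument, which turns a weak$^*$ null sequence with continuous differences into a wuC series.

\begin{proposition}
\label{pr:stopping}
Suppose that $z\in X^*$ satisfies \eqref{eq:X}. If $(u_j)$ is a weak$^*$ null sequence in $X$ such that $u_i-u_j\in X_c$ for all $i,j$, then $z(u_j)\to 0$.
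\end{proposition}

\begin{proof}
Extend $z$ to a bounded functional on $L_\infty(\RR^n;V)$, still denoted by $z$. The sum of the moduli of its coordinates is a positive functional on $L_\infty(\RR^n)$, and its restriction to $C(\Sph)$ is a finite measure $\mu$ on $\Sph$ such that
\begin{equation}
\label{eq:control}
\abs{z(\varphi u)}\leq\norm{u}_\infty\int\abs{\varphi}\,d\mu\qquad\text{for }\varphi\in C(\Sph),\ u\in L_\infty(\RR^n;V).
\end{equation}

Suppose that the conclusion fails. After extracting and rescaling, we have $\norm{u_j}\leq 1$ and $z(u_j)\geq 2\eta>0$ for all $j$. These conditions and the hypotheses are preserved if each $u_j$ is replaced with an element of $\conv\set{u_i:i\geq j}$. The continuous fields $u_j-u_1$ are bounded in the Hilbert space $L_2(\mu;V)$. By Mazur's theorem and a further extraction, we may thus assume that
\begin{equation}
\label{eq:variation}
\sum_j\int\abs{u_{j+1}-u_j}\,d\mu\leq\eta .
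\end{equation}
By the triangle inequality, every subsequence satisfies \eqref{eq:variation} as well.

We select a subsequence $(v_j)$ of $(u_j)$ by induction. Once $v_1,\ldots,v_{j-1}$ have been chosen, set
$$
s_j=\sum_{i=1}^{j-2}\abs{v_{i+1}-v_i}\qquad\text{and}\qquad\varphi_j=\max\set{0,1-s_j}\in C(\Sph),
$$
where $s_1=s_2=0$. By \eqref{eq:rich}, we can choose $v_j$ so far along the sequence that $\norm{w_j-\varphi_jv_j}_\infty\leq 2^{-j}$ for some $w_j\in X$.

We claim that $\sum_j(w_j-w_{j+1})$ is wuC. Write
$$
\varphi_jv_j-\varphi_{j+1}v_{j+1}=\varphi_j(v_j-v_{j+1})+(\varphi_j-\varphi_{j+1})v_{j+1}.
$$
The functions $\varphi_j$ decrease and take values in $[0,1]$, so the moduli of the last terms add up to at most $1$ almost everywhere. At any point where $\varphi_J>0$, we have $\sum_{j\leq J}\abs{v_j-v_{j+1}}\leq s_J+4\leq 5$. It follows that $\sum_j\varphi_j\abs{v_j-v_{j+1}}\leq 5$ everywhere. Hence $\sum_j\abs{w_j-w_{j+1}}\leq 8$ almost everywhere, which proves the claim.

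Next, $(w_j)$ is weak$^*$ null. Indeed, for each $f\in L_1(\RR^n;V)$ the sequence $(\varphi_jf)$ converges in norm, while $(v_j)$ is bounded and weak$^*$ null. So the weak$^*$ sum of our series is $w_1$, and \eqref{eq:X} yields $z(w_j)\to 0$. However, $1-\varphi_j\leq s_j$, so \eqref{eq:control} and \eqref{eq:variation} give
$$
z(w_j)\geq z(v_j)-\int s_j\,d\mu-2^{-j}\norm{z}\geq\eta-2^{-j}\norm{z}.
$$
This is a contradiction.
\end{proof}

Item (a) now follows by applying Proposition \ref{pr:stopping} twice, and the other items reduce to it by adding one variable.

\begin{proof}[Proof of Theorem \ref{th:2}]
(a) Let $z\in X^*$ satisfy \eqref{eq:X}. As $Y$ is separable, we only need to check that $z(u_j)\to 0$ for every weak$^*$ null sequence $(u_j)$ in $B_X$. By Lemma \ref{lm:density}, each $u_j$ is the weak$^*$ limit of a sequence $(v_{j,i})_i$ in $cB_{X_c}$. Proposition \ref{pr:stopping}, applied to $(u_j-v_{j,i})_i$, shows that $z(v_{j,i})\to z(u_j)$. By metrizability we can then choose a weak$^*$ null sequence $(v_j)$ in $cB_{X_c}$ with $z(v_j)-z(u_j)\to 0$. A second application of the proposition gives $z(v_j)\to 0$, as required.

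Before going on, we note that if $P:X\to G^*$ is a weak$^*$ continuous surjection, then $G$ has property (X). Indeed, if $z\in G^{**}$ satisfies \eqref{eq:X} then so does $z\circ P$. Hence $z\circ P$ is an element of $Y$ that vanishes on $\ker P$, and the closed range theorem shows that $z\in G$. We also fix a nonzero $\psi\in C_c^\infty(\RR)$, and write points of $\RR^{n+1}$ as $(x,t)$.

(b) By Wolfe's theorem (\cite[Chapter IX]{Whitney}, \cite[4.1.19]{Federer}), the dual of Whitney's space consists of the $k$-forms $\omega$ on $\RR^n$ with $\omega,d\omega\in L_\infty$, and its weak$^*$ topology is that of weak$^*$ convergence of $\omega$ and $d\omega$. Let $\Aop$ be the exterior derivative on $(k+1)$-forms in $\RR^{n+1}$. Its symbol is exterior multiplication by $\xi$, which has constant rank. An element of $X$ has the form $u=\gamma+dt\wedge\beta$, where $\gamma$ and $\beta$ do not involve $dt$ and $\partial_t\gamma=d_x\beta$. Define
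$$
Pu=\int\psi(t)\beta(\cdot,t)\,dt,\qquad\text{so that}\qquad d(Pu)=-\int\psi'(t)\gamma(\cdot,t)\,dt .
$$
These formulas show that $P$ is a weak$^*$ continuous operator into the flat $k$-forms. It is onto: if $\chi\in C_c^\infty(\RR)$ satisfies $\int\psi\chi'=1$ and $\omega$ is a flat form, then $u=d(\chi(t)\omega)$ belongs to $X$ and $Pu=\omega$.

(c) Let $\Aop$ act on fields of symmetric $m$-tensors in $\RR^{n+1}$ by $(\Aop u)_{ijI}=\partial_iu_{jI}-\partial_ju_{iI}$, where $I$ runs over the $(m-1)$-tuples of indices. The kernel of $A(\xi)$ is spanned by $\xi^{\otimes m}$, so $\Aop$ has constant rank. The space $X$ consists of the bounded fields $u=D^mf$, with $f$ determined up to a polynomial of degree less than $m$. Thus $Pu=\int\psi^{(m)}(t)f(\cdot,t)\,dt$ is well defined, and
$$
\partial^\alpha(Pu)=(-1)^{m-\abs{\alpha}}\int\psi^{(\abs{\alpha})}(t)\,\partial_x^\alpha\partial_t^{m-\abs{\alpha}}f(\cdot,t)\,dt\qquad\text{for }\abs{\alpha}\leq m .
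$$
So $P:X\to W^{m,\infty}(\RR^n)$ is weak$^*$ continuous. If $\chi\in C_c^\infty(\RR)$ satisfies $\int\psi^{(m)}\chi=1$, then $P$ maps $D^m(\chi(t)g(x))$ to $g$ for each $g\in W^{m,\infty}(\RR^n)$. Hence $P$ is onto.

The last assertions are standard consequences of property (X) \cite{GT,Godefroy}. The property does not depend on the choice of an equivalent norm, and it passes to closed subspaces by the argument given after (a). If $G$ has it, then every predual of $G^*$ is contained in $G$ by Lemma \ref{lm:wuc}, and is therefore equal to $G$. Finally, the limit in $G^{**}$ of a weakly Cauchy sequence in $G$ satisfies \eqref{eq:X} because $\ell_1$ is weakly sequentially complete.
\end{proof}

\begin{remark}
Theorem \ref{th:1} cannot be upgraded to property (X) in general. By Remark \ref{rm:free} we have $\FF_1^0(c_0)=\FF(c_0)$, and this space contains a complemented copy of $c_0$ \cite{GK}. It can therefore be renormed as a sum $c_0\oplus_1G$, whose dual has more than one predual. So in infinite dimensions the conclusion depends on the specific norm, which enters our proof through Proposition \ref{pr:local}.
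\end{remark}

\section*{AI disclosure statement}

The results and the text of this note were produced by an AI system. They have not been independently refereed.

\end{document}
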